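\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{assumption}{Assumption}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\gc}{g_{\mathcal C}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Cylindrical singularities become symmetric at power rates]
{Cylindrical singularities of Ricci flow\\ become symmetric at power rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary compact solutions of Ricci flow near singular points modeled on a round
cylinder $\mb R^k\times\mc S^m$. Convergence to the cylinder can be as slow as
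$1/|\log(T-t)|$. We prove that the rescaled metric is nonetheless within $(T-t)^\gamma$ of an
exactly $\mathrm O(m+1)$-invariant metric for every $\gamma<\min\{m,4\}/(2m-2)$, and that this
threshold is optimal. We also show that the Angenent--Knopf profile forms in the nondegenerate
axial directions, and that the remaining axial directions split off at a power rate. We make no
symmetry, curvature, Type-I, or nondegeneracy assumptions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A geometric flow often has more symmetry near a singularity than its initial data had.
Angenent and Knopf \cite{AK04,AK07} showed that rotationally symmetric Ricci flow neckpinches
approach the shrinking cylinder, and so gain a translational symmetry, at the rate
$1/|\log(T-t)|$. Gang and Knopf \cite{GK15} showed that mean curvature flow neckpinches gain
rotational symmetry. For Ricci flow, Isenberg, Knopf, and \v Se\v sum \cite{IKS16} found the
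first examples of the latter phenomenon, among warped Berger metrics on $\mc S^1\times\mc S^3$.
In their examples the scale-invariant eccentricity decays like a \emph{power} of $T-t$, far
faster than the distance to the cylinder. They proposed symmetry enhancement as a general
principle. Their proofs apply the maximum principle to the functions in their \emph{Ansatz}.

Much is now known about cylindrical singularities without symmetry. Cylindrical tangent flows
are unique, by work of Colding--Minicozzi \cite{CM} in the Type-I case and of Fang--Li \cite{FL}
and Bamler--Lai \cite{BL} in general. These results compare the solution with the cylinder itself,
so the rates they can give in general are logarithmic. For ancient solutions with a dominant
quadratic mode, the expansions of \cite{BL} control the asymmetry to every logarithmic order.
Brendle's neck improvement theorem \cite{Bre20} and its variants (see \cite{Fang}) do give
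geometric decay, but to iterate them one must control the geometry far from the center of the
neck. That control has come from positive curvature, which general solutions in dimensions
$n\geq4$ lack.

In this paper, we prove symmetry enhancement at a power rate for every round cylindrical
singularity, and we find the best exponent. Let $k\geq1$, $m\geq2$, and $n=k+m$. Let $g_S$ be the
round metric on $\mc S^m$ with $\Rc=\frac12g_S$, and let $\gc=dy^2+g_S$ on
$\mc C=\mb R^k\times\mc S^m$. Our only hypothesis is the following.

\begin{assumption}
$\big(\mc M^n,g(t)\big)$, $0\leq t<T<\infty$, is a Ricci flow on a closed manifold, and
$p\in\mc M$ is a point at which the rescaled metrics
\[
G(s):=(T-t)^{-1}g(t),\qquad s:=-\log(T-t),
\]
converge to $(\mc C,\gc)$ in the smooth pointed sense as $s\to\infty$.
\end{assumption}

By \cite[Theorem~1.10]{BL}, such a point exists whenever one tangent flow at time $T$, in the
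sense of \cite{Bam}, is the shrinking cylinder $\mb R^k\times\mc S^m$.

We write $B_s(\rho)$ for the $G(s)$-ball of radius $\rho$ about $p$. A \emph{warped product} is
a metric $g_{\mc B}+\vr\,g_S$ on an open subset $\mc B^k\times\mc S^m$ of $\mc M$, with $\vr$ a
function on $\mc B$. These are precisely the metrics invariant under the action of
$\mathrm O(m+1)$ on the second factor. We call a family of pointed metrics $(G,x)$
\emph{asymptotically cylindrical of size $\vr$} if $(\vr^{-1}G,x)$ converges smoothly to
$(\mc C,\gc)$, uniformly in $x$. We set
\[
\gamma_m:=\frac{\min\{m,4\}}{2(m-1)}.
\]

\begin{main}
For every solution satisfying the Assumption, there is an integer $j\in\{0,\dots,k\}$ such that
the following hold for all $A,N<\infty$, $\gamma<\gamma_m$, and $\alpha<\frac12$.
\medskip

\noindent\textsc{(i)} For large $s$, some neighborhood of $B_s(A\sqrt s)$ is an $\mc S^m$-bundle
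over a ball in $\mb R^k$, whose projection $y$ satisfies $y(p)=0$ and
$\langle\nabla y_a,\nabla y_b\rangle_{G(s)}=\delta_{ab}+o(1)$. At its points, $G(s)$ is
asymptotically cylindrical of size
\[
\vr=1+\frac{y_1^2+\cdots+y_j^2}{4s}.
\]

\noindent\textsc{(ii)} For large $s$, there is a warped product $\bar G(s)$ such that
\[
|G(s)-\bar G(s)|_{C^N}\leq(T-t)^\gamma\qquad\text{on }B_s(A\sqrt s).
\]
For every $k$ and $m$, there are solutions for which this fails for all $\gamma>\gamma_m$ and
$N\geq2$.
\medskip

\noindent\textsc{(iii)} There are solutions $z_1,\dots,z_{k-j}$ of the heat equation on some
$\mc M\times[t_0,T)$ such that for large $s$,
\[
\big|\langle\nabla z_a,\nabla z_b\rangle_{g(t)}-\delta_{ab}\big|
+\sqrt{T-t}\,|\nabla^2z_a|_{g(t)}\leq(T-t)^\alpha\qquad\text{on }B_s(A\sqrt s).
\]

\noindent\textsc{(iv)} If $j=k$, then $p$ has a fixed neighborhood $\Omega$ on which the
singularity is Type-I and isolated, in the sense that the singular points of $\Omega$ form a set
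of $g(t)$-diameter $O(\sqrt{T-t})$. Moreover:

\textsc{(a)} as $d(x):=\limsup_{t\nearrow T}d_{g(t)}(p,x)$ decreases to zero, one has
\[
R(x,T)=\big(4m+o(1)\big)\,d^{-2}|\log d|;
\]

\textsc{(b)} if $x\in\Omega$ and $R=R(x,t)$ is large enough, then $R\,g(t)$ is $R^{-\gamma}$-close
in $C^N$ to a warped product on its ball of radius $A$ about $x$.
\end{main}

In dimension four, the threshold is $3/4$ for necks $\mb R\times\mc S^3$ and $1$ for bubble
sheets $\mb R^2\times\mc S^2$. So the exponent $1+\delta$ obtained in \cite{IKS16} does not persist
outside their \emph{Ansatz}. For $m\leq4$, the obstruction is a mode that bends the axis of the
cylinder. For $m\geq4$, it is a mode that makes the fibers ellipsoidal.

The theorem applies to Type-II singularities, such as the degenerate neckpinches of
\cite{AIK15}. Part~\textsc{(i)} shows that their caps eventually leave $B_s(A\sqrt s)$, and we
do not describe the caps themselves. In particular, we do not prove a canonical neighborhood
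theorem when $j<k$. We make no claim at the endpoint $\gamma=\gamma_m$. The solutions that we use
to show optimality collapse globally.
\smallskip

The proof rests on one observation. A region at rescaled distance $A\sqrt s$ influences the
center of the neck by at most $e^{-cA^2s}=(T-t)^{cA^2}$, whatever its geometry. So a curvature
bound on $B_s(A\sqrt s)$ that is \emph{independent of $A$} can replace positivity of curvature in
a neck improvement argument. Part~\textsc{(i)} supplies this bound.

Several of our tools are adapted from earlier work. We tie the radius of a chart to the size of
the perturbation, as in the \textsc{pde--odi} principle of \cite{BL}, and we separate modes in the
manner of Merle--Zaag \cite{MZ98}. The passage from bounded $y$ to $|y|\sim\sqrt s$ by moving
the center goes back to Herrero--Vel\'azquez \cite{HV92}. Sun--Xue \cite{SX} obtained the
corresponding normal form for mean curvature flow, and showed that nondegenerate singularities
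are isolated there. Section~\ref{Sharper} is modeled on Brendle's neck improvement
\cite{Bre20}. Hessians of solutions of the heat equation are used to split ancient solutions in
\cite{LQSW}.

Section~\ref{Equations} collects the basic facts we need, two of which are proved in
Appendices~\ref{Local} and~\ref{Linear}. Section~\ref{Control} finds the leading asymptotics at
$p$. Section~\ref{Singular} proves Part~\textsc{(i)} and all of Part~\textsc{(iv)} except
\textsc{(b)}. Section~\ref{Sharper} proves the estimates in \textsc{(ii)} and \textsc{(iv)(b)},
and Section~\ref{Degenerate} proves \textsc{(iii)}. Appendix~\ref{Optimal} shows that $\gamma_m$
is optimal.

\section{Ricci flow equations near the cylinder}\label{Equations}

We fix an integer $N\geq10$ and exponents $\gamma\in(0,\gamma_m)$ and
$\alpha\in(\frac14,\frac12)$. We advance in steps that multiply $T-t$ by a constant
$\theta\leq\frac1{100}$, chosen small depending only on $n,N,\gamma,\alpha$, and we set
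$\ell:=-\log\theta$. Constants $C_0$ are independent of $\theta$. Constants $C$ may depend on it.

Let $g(t)$ be a Ricci flow. The Ricci--DeTurck flow with background $g(t)$ is the equation
$\partial_t\hat g=-2\Rc(\hat g)+\mc L_W\hat g$, where
$W^c=\hat g^{ab}(\hat\Gamma^c_{ab}-\Gamma^c_{ab})$. For $w=\hat g-g$, it takes the form
\begin{equation}\label{DeTurck}
\partial_tw=\Delta_Lw+(\hat g^{ab}-g^{ab})\nabla_a\nabla_bw+\nabla w*\nabla w+\Rm*w*w,
\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian and the contractions depend smoothly on $w$. If
$\Psi_t$ is the flow of $-W$, then $\Psi_t^*\hat g$ is a Ricci flow, and $\Psi_t$ solves harmonic
map heat flow from it to $g(t)$.

\begin{lemma}\label{Persist}
Let $(\mc M_\nu,g_\nu(t))$, $0\leq t\leq t_\nu\leq t_*<\vr$, be closed Ricci flows such that
$(g_\nu(0),x_\nu)$ converges to $dy^2+\vr g_S$ in the pointed $C^{10}$ sense. Then the flows
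converge to $dy^2+(\vr-t)g_S$ in $C^5_{\rm loc}$, uniformly on $[0,t_\nu]$, and smoothly for $t$
bounded away from zero.
\end{lemma}

\begin{proof}
Pseudolocality \cite[Theorem~10.3]{Per02} bounds the curvature on each fixed ball for a short
time. Neither the bound nor the time depends on the ball. Shi's estimates, in the form
\cite[Theorem~3.29]{MT07}, bound the derivatives up to $t=0$. So every subsequential limit is
complete with bounded curvature, and it is the shrinking cylinder by \cite{CZ06}. We repeat this
finitely many times.
\end{proof}

The next result is our only means of controlling the part of the manifold that we cannot see.

\begin{lemma}\label{Gaussian}
Given $\Lambda$, there are $c>0$ and $D_0$, depending only on $n,N,\Lambda$, with the following
property. Let $g(t)$ and $\tilde g(t)$, $0\leq t\leq t_1\leq1$, be possibly incomplete Ricci flows
with $g(0)=\tilde g(0)$. Suppose that $B_{g(0)}(x,D)$ is relatively compact, where $D\geq D_0$, that
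both flows satisfy $|\nabla^a\Rm|\leq\Lambda$ there for $a\leq3$, and that $B_{g(0)}(x,1)$ has volume
at least $\Lambda^{-1}$. Then
\[
|\tilde\nabla^a(g-\tilde g)|(x,t)\leq e^{-cD^2}\qquad\text{for }a\leq N+5.
\]
\end{lemma}

For tensors on $\mc C$, we use the norm
\[
\|u\|:=\sup_{x\in\mc C}e^{-|y(x)|}\,|u|_{C^{N,1/2}(B(x,1))}
\]
and the Hilbert space $\mc G:=L^2(e^{-|y|^2/4})$. We write $\mc C_D:=\{|y|<D\}$. Solving the
linearization of \eqref{DeTurck} on $dy^2+(1-t)g_S$ until $t=1-\theta$, and then rescaling to
$\gc$, defines the operator
\[
\mc P:=e^{\ell L},\qquad L:=\Delta-\tfrac12y\cdot\nabla+2\Rm.
\]
The operator $L$ is self-adjoint in $\mc G$ with discrete spectrum. If $Lu=-\mu u$, we say that $u$
has \emph{rate} $\mu$. We let $\Pi_\mu$ be the orthogonal projection onto the eigentensors of rate
less than $\mu$. Let $\mu_0:=1/(2m-2)$, and let $\vp$ denote any first spherical harmonic.

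\begin{lemma}\label{Spectrum}
\textsc{(a)} The eigentensors of rate less than $\mu_0$ span $E^+\oplus E^0\oplus E^g$, where
\begin{itemize}
\item $E^+$ is spanned by $g_S$, of rate $-1$, and the $y_ag_S$, of rate $-\frac12$;
\item $E^0$ consists of the tensors $H_Q:=h_Q\,g_S$, of rate $0$, where $Q$ is a symmetric
matrix and $h_Q:=y^TQy-2\tr Q$;
\item $E^g$ is spanned by the $dy_a\,dy_b$, of rate $0$, and the $\vp g_S$, of rate
$\mu_0-\frac12$. It consists of the tensors $\mc L_X\gc$ with $X=By+\nabla\vp$ and $B$ a symmetric matrix.
\end{itemize}

\textsc{(b)} Every eigentensor of rate less than $\gamma_m$ has the form $I+\mc L_X\gc$, where $I$
is $\mathrm O(m+1)$-invariant, and $I$ and $X$ are polynomial in $y$.

\textsc{(c)} For $0\leq\mu\leq1$, one has
$\|\mc P(1-\Pi_\mu)u\|\leq C_0\,\theta^\mu\sup e^{-|y|}|u|$.
\end{lemma}

We denote the projections onto the spaces in \textsc{(a)} by $\Pi^+,\Pi^0,\Pi^g$. We define $Q(u)$
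by $\Pi^0u=H_{Q(u)}$, and we let $\kappa(u)$ be the coefficient of $g_S$ in $u$.

\section{Controlling the evolving geometries}\label{Control}

\subsection{A single step}
Let $K$ be a large constant depending on $\theta$, and set $D=D(\ve):=K\sqrt{\log(1/\ve)}$. Then
$\ve e^{4D}\to0$ as $\ve\to0$, while $e^{-cD^2}=\ve^{cK^2}$.

An \emph{$\ve$-chart} for a metric $G$ at $x$ is a pair $(\Phi,u)$ as follows. The map
$\Phi:\mc C_D\to\mc M$ is an embedding with $x\in\Phi(\{0\}\times\mc S^m)$. The tensor $u$ is
smooth and supported in $\mc C_{4D}$, with $\|u\|\leq\ve$, and $\Phi^*G=\gc+u$ on $\mc C_D$.

\begin{lemma}\label{Step}
Let $g(t)$, $0\leq t\leq1-\theta$, be a closed Ricci flow, and let $(\Phi,u)$ be an $\ve$-chart for
$g(0)$ at $x$, with $\ve$ small. Then there are an embedding $\Phi'$ of $\mc C_{2D}$ with
$x\in\Phi'(\{0\}\times\mc S^m)$ and a tensor $u'$ supported in $\mc C_{3D}$ such that
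$\theta^{-1}\Phi'^*g(1-\theta)=\gc+u'$ on $\mc C_{2D}$, and:

\textsc{(a)} the tensor $u'-\mc P(1-\Pi^g)u$ is $o(\ve)$ in $\|\cdot\|$ and $O(\ve^2)$ in $\mc G$;

\textsc{(b)} with $Q=Q(u)$, one has $Q(u')=Q-4\ell Q^2+O\big(\ve\|u-H_Q\|+\ve^3\big)$;

\textsc{(c)} on compact sets, $\Phi^{-1}\circ\Phi'$ is $O(\ve)$-close in $C^1$ to the dilation
$y\mapsto\sqrt\theta\,y$.
\end{lemma}

If $\ve'$ is comparable to $\ve$, then $D(\ve')/D(\ve)\to1$. So $(\Phi',u')$ is an $\ve'$-chart
whenever $\|u'\|\leq\ve'$, with room left for bounded translations and small dilations of $y$.

\begin{proof}
Solve \eqref{DeTurck} on all of $\mc C$, with background $dy^2+(1-t)g_S$ and $w(0)=u$. The
unweighted norm of $u$ is at most $C\ve e^{4D}=o(1)$, so the solution exists until $t=1-\theta$ and
stays uniformly small. Schauder estimates with exponential weights give
\[
w=w_1+w_2+w_3,\qquad |w_a|\leq C\ve^ae^{a|y|},
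\]
where $w_1$ solves the linearized equation and $w_2$ is a bounded quadratic expression in $u$.
These bounds hold in $C^{N,1/2}$, and with any number of derivatives at the final time.

The Ricci flows $\Phi^*g(t)$ and $\Psi_t^*\hat g(t)$ agree on $\mc C_D$ at $t=0$. By
Lemma~\ref{Persist}, they satisfy the hypotheses of Lemma~\ref{Gaussian} on $\mc C_{3D/4}$, with
$\Lambda=\Lambda(\theta)$. For $K$ large, they therefore differ by at most $\ve^4$ in $C^{N+5}$ on
$\mc C_{D/2}$.

We define $\Phi'$ on $\mc C_{3D}$ by composing $\Phi\circ\Psi_{1-\theta}^{-1}$ with three maps. The
first is the dilation $y\mapsto\sqrt\theta\,y$. The second is a translation of size $O(\ve)$ that
returns $x$ to $\{y=0\}$. The third is the time-one flow of $-X$, where $X=By+\nabla\vp$ satisfies
$\mc L_X\gc=\Pi^g\mc Pu$. This gives \textsc{(c)}. Because $3\sqrt\theta<\frac12$, the new
perturbation on $\mc C_{3D}$ equals
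\[
\mc P(1-\Pi^g)u+O(\ve^2e^{|y|/2}),\qquad\text{where}\quad
\mc P(1-\Pi^g)u=O(\ve e^{|y|/2}).
\]
We cut it off between $|y|=2D$ and $|y|=3D$. This costs $C\ve e^{-D}$ in $\|\cdot\|$ and $O(\ve^3)$
in $\mc G$, which proves \textsc{(a)}.

For \textsc{(b)}, we first discard terms that lie within the stated error. The field $X$ has size
$O(\|u-H_Q\|)$, and $\Pi^0\mc L_X\gc=0$. The translation is harmless because
$\Pi^0\partial_{y_a}H_Q=0$. And $w_2$ changes by $O(\ve\|u-H_Q\|)$ if $u$ is replaced by $H_Q$.

It remains to compute the second-order term of the formal solution with initial data $H_Q$.
That solution has the form $g_{ab}\,dy_a\,dy_b+(1-t)e^\phi g_S$, with
$g_{ab}=\delta_{ab}+O(|Q|^2)$. A warped product Ricci flow satisfies
$(\partial_t-\Delta)\log\vr=-1/\vr$, and in our gauge the $y_a$ solve the heat equation. Hence
\[
\partial_t\phi=g^{ab}\partial_a\partial_b\phi+\frac{1-e^{-\phi}}{1-t}.
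\]
In rescaled variables, this reads
$\partial_s\phi=\Delta_y\phi-\frac12y\cdot\nabla\phi+\phi-\frac12\phi^2+O(|Q|^3)$. The component of
$h_Q^2$ in Hermite degree two is $8h_{Q^2}$. So the matrix of $\phi$ changes by $-4\ell Q^2$ in
time $\ell$. The same holds for $e^\phi-1$, since the quadratic correction $\frac12h_Q^2$ is the same
at both ends.
\end{proof}

\subsection{The shape of the metric}
We now iterate at the point $p$.

\begin{lemma}\label{Shape}
There are times $s_i=s_0+i\ell$ and $\ve_i$-charts $(\Phi_i,u_i)$ for $G(s_i)$ at $p$, each
obtained from the previous one by Lemma~\ref{Step}, such that $2^{-i}\ve_0\leq\ve_i\leq C/s_i$. The
matrices $Q_i=Q(u_i)$ satisfy
\begin{equation}\label{Qlaw}
\|u_i-H_{Q_i}\|=o(s_i^{-1})\qquad\text{and}\qquad Q_{i+1}=Q_i-4\ell Q_i^2+o(s_i^{-2}).
\end{equation}
For some $j\in\{0,\dots,k\}$, exactly $j$ eigenvalues of $4s_iQ_i$ tend to $1$, and the others tend
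to $0$.
\end{lemma}

\begin{proof}
Let $U_i^+$ and $U_i^0$ be fixed multiples of $\|\Pi^+u_i\|_{\mc G}$ and of the operator norm
$|Q_i|$, and let $U_i^-:=\|(1-\Pi^+-\Pi^0)u_i\|$. We choose the multiples so that
$\|u_i\|\leq U_i^++U_i^0+U_i^-$. Given a small $\ve_0$, the Assumption provides a first chart for
which this sum is at most $\ve_0$, as soon as $s_0$ is large. We define
\[
\ve_{i+1}:=U^+_{i+1}+U^0_{i+1}+\tfrac12\ve_i.
\]
As long as $\ve_i\leq\ve_0$, Lemmas~\ref{Spectrum} and~\ref{Step} give
\begin{equation}\label{Modes}
U^+_{i+1}\geq10U_i^+-C\ve_i^2,\quad
|U^0_{i+1}-U^0_i|\leq C\ve_i^2,\quad
U^-_{i+1}\leq C_0\theta^{\mu_0}U_i^-+o(\ve_i).
\end{equation}
So the bound $U_i^++U_i^0+U_i^-\leq\ve_i$ is inherited, and $\frac12\ve_i\leq\ve_{i+1}\leq C\ve_i$.

The linearization of scalar curvature at $\gc$ sends $v(y)g_S$ to $-\frac m2v-m\Delta_yv$, so it is
injective on $E^+\oplus E^0$. The scalar curvature of $G(s)$ tends to $m/2$ near $p$. Therefore
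\[
U_i^++U_i^0\leq C_0U_i^-+C\ve_i^2+\omega(s_i),\qquad\text{where }\omega(s)\to0.
\]
For $\theta$ small, this yields $\ve_{i+1}\leq\frac34\ve_i+\omega(s_{i+1})$. Hence if $s_0$ is large,
the iteration never stops, and $\ve_i\to0$.

By \eqref{Modes}, we have $U_i^-=o(\ve_i)$. We claim that $U_i^+=o(\ve_i)$ too. Suppose that
$U_i^+\geq\beta\ve_i$ for some $\beta\in(0,\frac12)$ and some $i$ that is large depending on $\beta$.
Then $U^+_{i+1}\geq9U_i^+$ and $\ve_{i+1}\leq U^+_{i+1}+2\ve_i\leq U^+_{i+1}/\beta$. So the inequality
persists and $U_i^+$ grows, which is impossible.

The ratios $b_i:=U_i^0/\ve_i$ now satisfy $b_{i+1}=b_i/(b_i+\frac12)+o(1)$, so they converge to $0$ or
to $\frac12$. In the first case, $\ve_i$ decays exponentially, and the lemma holds with $j=0$. In
the second case, $\ve_i$ is comparable to $|Q_i|$, and Lemma~\ref{Step} gives
$Q_{i+1}=Q_i-4\ell Q_i^2+o(|Q_i|^2)$. So each ordered eigenvalue satisfies
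\begin{equation}\label{Eigen}
\lambda_{i+1}=\lambda_i-4\ell\lambda_i^2+o(|Q_i|^2).
\end{equation}
If the lowest eigenvalue satisfied $\lambda_i\leq-\beta|Q_i|$ at a large index, then by \eqref{Eigen}
it would keep doing so while decreasing. This contradicts $Q_i\to0$. So the negative part of $Q_i$
is $o(|Q_i|)$, and $|Q_i|$ is eventually the top eigenvalue. Then
$|Q_{i+1}|^{-1}=|Q_i|^{-1}+4\ell+o(1)$, whence $4s_i|Q_i|\to1$.

Finally, each ratio $\zeta_i=\lambda_i/|Q_i|$ satisfies $-o(1)\leq\zeta_i\leq1$ and
\[
\zeta_{i+1}=\zeta_i+\frac{\ell}{s_i}\big\{\zeta_i(1-\zeta_i)+o(1)\big\}.
\]
Since $\sum s_i^{-1}=\infty$, it converges to $0$ or to $1$.
\end{proof}

\section{Analysis of singularities}\label{Singular}

Next we follow the flow at points other than $p$. The coefficient $\kappa$ predicts the time at
which the sphere through such a point will collapse.

\begin{lemma}\label{Forecast}
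Let $g(t)$, $0\leq t<1$, be a closed Ricci flow, let $(\Phi,u)$ be an $\ve$-chart for $g(0)$ at $x$,
and let $\kappa=\kappa(u)$. As $\ve\to0$, the following hold uniformly for all $t\in[\frac12,1)$ with
$1+\kappa-t\geq\ve^{6/5}$. The metric $g(t)$ is asymptotically cylindrical of size $1+\kappa-t$ at $x$.
The covectors $d(y_a\circ\Phi^{-1})$ at $x$ approach a $g(t)$-orthonormal basis of the axial
covectors.
\end{lemma}

\begin{proof}
Divide the metric by $1+\kappa$, dilate $y$ by $\sqrt{1+\kappa}$, and cut off. This produces a
$C_0\ve$-chart whose coefficient of $g_S$ is $O(\ve^2)$. We alternate this normalization with
Lemma~\ref{Step}. We obtain times $t_l$, scales $\vr_l$, and $\ve_l$-charts for $\vr_l^{-1}g(t_l)$ at
$x$, with $t_0=0$, $\vr_0=1+\kappa$, and
\[
t_{l+1}=t_l+(1-\theta)\vr_l,\qquad
\vr_{l+1}=\theta\vr_l\big(1+O(\ve_l^2)\big),\qquad
\ve_l=C_0\,\ve\,\theta^{-2l/3}.
\]
Indeed, once the $g_S$ mode is removed, Lemma~\ref{Spectrum} shows that one round multiplies the
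norm by at most $C_0\theta^{-1/2}\leq\theta^{-2/3}$.

As long as $\theta^l\geq\ve^{5/4}$, we have $\ve_l\leq C_0\ve^{1/6}$, $\vr_l=(1+o(1))\theta^l$, and
\[
|t_l+\vr_l-(1+\kappa)|\leq C\sum_{l'<l}\theta^{l'}\ve_{l'}^2\leq C\ve^2\theta^{-l/3}\leq\ve^{3/2}.
\]
If also $t_l\leq t$, then $\vr_l\geq\frac12\ve^{6/5}$, and so $\theta^{l+1}\geq\ve^{5/4}$. Hence we can
continue to the index $l_*$ with $t_{l_*}\leq t<t_{l_*}+(1-\theta)\vr_{l_*}$. Lemma~\ref{Persist}
then gives the first claim.

Let $\omega_l$ be the covector $\sqrt{\vr_l}\,dy_a$ of the $l$-th chart at $x$. By
Lemma~\ref{Step}\textsc{(c)}, one has $|\omega_{l+1}-\omega_l|_{g(t_{l+1})}\leq C\ve_l$. At $x$ and at
each time $t'\leq t$, we have shown that $\Rc\leq(\frac12+o(1))(1+\kappa-t')^{-1}g$. So between the
times $t_{l+1}$ and $t$, the norm of a fixed covector grows by a factor of at most
$C\theta^{-3(l_*-l)/5}$. Since $\frac35<\frac23$,
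\[
|\omega_{l_*}-\omega_0|_{g(t)}\leq C\sum_{l<l_*}\ve_l\,\theta^{-3(l_*-l)/5}\leq C\ve_{l_*}=o(1).
\]
The second claim holds for $\omega_{l_*}$ by Lemma~\ref{Persist}, and therefore for $\omega_0$.
\end{proof}

Let $\Omega_i:=\Phi_i(\mc C_1)$ and $\xi_i:=y\circ\Phi_i^{-1}$. These do not depend on time. Given
$x\in\Omega_i$, we translate the chart $\Phi_i$ so that it is centered at $x$. By \eqref{Qlaw}, the
coefficient of $g_S$ becomes
\begin{equation}\label{kappa}
\kappa(x)=\xi_i^TQ_i\,\xi_i+o(s_i^{-1})\geq-o(s_i^{-1}).
\end{equation}

\begin{corollary}\label{Profile}
Part~\textsc{(i)} of the Main Theorem holds.
\end{corollary}

\begin{proof}
Given $s$, choose $i$ so that $\lambda:=e^{s_i-s}$ satisfies $\theta\leq4A^2s\lambda\leq1$. Then
$s_i/s\to1$. In the flow that starts from $G(s_i)$ and ends at time $1$, the time $s$ corresponds to
$1-t=\lambda$. By \eqref{kappa}, one has $1+\kappa-t\geq\lambda/2\gg\ve_i^{6/5}$, so
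Lemma~\ref{Forecast} applies at every point of $\Omega_i$.

Thus the components of $y:=\xi_i/\sqrt\lambda$ have asymptotically $G(s)$-orthonormal gradients.
The map $y$ fibers $\Omega_i$ over a ball of radius at least $2A\sqrt s$, so
$\Omega_i\supset B_s(A\sqrt s)$. The size of $G(s)$ at $x$ is
$1+\kappa/\lambda=1+y^TQ_iy+o(1)$. We rotate $y$ to diagonalize $Q_i$ and apply Lemma~\ref{Shape}.
\end{proof}

The same proof applies at all rescaled times within $\ell$ of $s$. Let
\[
g_s(t):=e^sg\big(T-e^{-s}(1-t)\big),\qquad 0\leq t\leq1-\theta,
\]
be the flow that runs from $G(s)$ to $\theta G(s+\ell)$. Near each point of $B_s(A\sqrt s)$ or
$B_{s+\ell}(A\sqrt s)$, it is smoothly $o(1)$-close to $dy^2+(\vr-t)g_S$ for some
$1\leq\vr\leq C(A)$. This has two consequences for $s\geq s(A)$. First, on these sets,
\begin{equation}\label{Bounded}
|\nabla^a\Rm|\leq\Lambda_a\quad\text{and}\quad\operatorname{inj}\geq\Lambda_0^{-1},\qquad
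\text{with $\Lambda_a=\Lambda_a(\theta)$ independent of $A$.}
\end{equation}
Second, the distances $r$ and $r'$ from $p$ in $G(s)$ and $G(s+\ell)$ satisfy
\begin{equation}\label{Distance}
r\leq2\sqrt\theta\,r'+C(A)\leq\tfrac15r'+C(A)\qquad\text{on }B_{s+\ell}(A\sqrt s).
\end{equation}
To see this, cut a minimizing geodesic at the final time into pieces of a large fixed length. On
a shrinking cylinder, distances decrease by no more than the diameter of the sphere.

\begin{corollary}\label{Isolated}
If $j=k$, the singularity is Type-I and isolated on some $\Omega=\Omega_{i_0}$, and
\textsc{(iv)(a)} holds.
\end{corollary}

\begin{proof}
By Lemma~\ref{Step}\textsc{(c)}, the sets $\Omega_i$ are nested, and
$\xi_{i+1}=\theta^{-1/2}\xi_i+o(1)$ on $\Omega_{i+1}$. Their intersection has diameter
$O(\sqrt{T-t})$, and we set $\sigma=0$ there.

Now let $x\in\Omega_i$ with $|\xi_i|\geq\frac12\sqrt\theta$; this includes all of
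$\Omega_i\setminus\Omega_{i+1}$. By \eqref{kappa}, one has
$\kappa=(1+o(1))|\xi_i|^2/(4s_i)\gg\ve_i^{6/5}$. So Lemma~\ref{Forecast} applies up to time $T$.
Together with the Assumption, it shows that for $s\geq s_i$, the metric $g(t)$ is asymptotically
cylindrical at $x$ of size
\begin{equation}\label{Size}
T-t+\sigma(x),\qquad\text{where}\quad\sigma(x):=\frac{e^{-s_i}|\xi_i(x)|^2}{4s_i}.
\end{equation}
At earlier times, $x$ is within bounded rescaled distance of $p$. This proves the Type-I bound,
and shows that the curvature stays bounded away from $\bigcap\Omega_i$.

On each of these shells, $e^{-s_i/2}|\xi_i|$ has gradient of length $1+o(1)$ for all $s\geq s_i$.
These functions agree on overlaps up to factors $1+o(1)$. The spheres have diameter
$O(\sqrt{T-t+\sigma})$. Summing over the shells between $x$ and $p$, we obtain
\begin{equation}\label{Radial}
d_{g(t)}(p,x)=(1+o(1))\,e^{-s_i/2}|\xi_i(x)|+O(\sqrt{T-t}).
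\end{equation}
Hence $\sigma=(1+o(1))\,d^2/(8|\log d|)$. Since $R(x,T)=(\frac m2+o(1))/\sigma$, the result follows.
\end{proof}

\section{Sharper estimates}\label{Sharper}

In this section, we compare the solution with warped products rather than with the cylinder. We
call a warped product \emph{admissible} on a set if at each point of that set, the fiber is tangent
to the eigenspace of the largest Ricci eigenvalue.

We only consider warped products that are close to cylinders of size at most $C(A)$. For these,
the top $m$ Ricci eigenvalues are separated from the others. So admissibility persists under
continuous deformation. Moreover, the fibers of an admissible warped product are graphs over the
spheres of the nearby cylinder, and so have diameter at most $C(A)$.

\begin{lemma}\label{Transport}
Let $g(t)$, $0\leq t\leq t_1\leq1$, satisfy \eqref{Bounded} on $B=B_{g(0)}(x,D)$, and let it be
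sufficiently close to a shrinking cylinder of size at most $C(A)$ near each point of $B$. Let $r$
be the initial distance from $x$. Suppose that $\bar G$ is a warped product, admissible on $B$, with
$|\bar G-g(0)|_{C^{N,1/2}}\leq\delta e^r$ there. If $D$ is large and $\delta e^D$ is small, depending on
$A$, then on $\{r<D/3\}$ there are a solution $w$ of \eqref{DeTurck} and admissible warped products
$\bar g(t)$ such that
\[
w(0)=\bar G-g(0),\qquad|w|_{C^{N,1/2}}\leq C\delta e^r,\qquad|g+w-\bar g|_{C^{N+5}}\leq e^{-cD^2}.
\]
The constant $c$ depends on the $\Lambda_a$ but not on $A$. The last norm is taken with respect to $g+w$.
\end{lemma}

\begin{proof}
Choose a smooth domain between $\{r<D-2\}$ and $\{r<D-1\}$. Solve \eqref{DeTurck} there with zero
boundary values, and with initial data $\bar G-g(0)$ cut off between $r=D-4$ and $r=D-3$. This
Dirichlet problem has a solution for as long as $|w|$ stays small; see \cite{Shi89}. While it does,
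\[
\big(\partial_t-\hat g^{ab}\nabla_a\nabla_b\big)|w|^2\leq C|w|^2.
\]
Let $\tilde r$ be a smoothing of $r$ with bounded gradient and Hessian. Comparison with
$C\delta^2e^{2\tilde r+Ct}$ gives $|w|\leq C\delta e^r$. So $w$ exists on $[0,t_1]$. Interior Schauder
estimates give the stated bound on $\{r<D-5\}$, and show that $\Psi_t$ moves points there by
$O(\delta e^D)$.

The Ricci flow $\tilde g:=\Psi_t^*(g+w)$ starts at $\bar G$. For each $a\in\mathrm O(m+1)$, the flow
$a^*\tilde g$ is defined on $\{r<3D/4\}$, because the fibers have bounded diameter. It too starts at
$\bar G$. By Lemma~\ref{Gaussian}, the two flows differ by at most $e^{-cD^2}$ on $\{r<D/2\}$. We
average $\tilde g$ over $\mathrm O(m+1)$, and let $\bar g$ be the push-forward of the average by
$\Psi_t$. It is admissible by continuity in $t$.
\end{proof}

Now let $K'$ be any constant with $cK'^2\geq2$, and set $D(\delta):=K'\sqrt{\log(1/\delta)}$ in this
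section. We say that $G(s)$ is \emph{$\delta$-symmetric} if there is a warped product $\bar G$,
admissible on $B_s(D(\delta))$, with $|\bar G-G(s)|_{C^{N,1/2}}\leq\delta e^r$ there.

\begin{lemma}\label{Improve}
There are $\delta_*>0$ and $s_*$, depending on $K'$, such that if $s\geq s_*$,
$e^{-s}\leq\delta\leq\delta_*$, and $G(s)$ is $\delta$-symmetric, then $G(s+\ell)$ is
$\theta^\gamma\delta$-symmetric.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence with $s\to\infty$ and $\delta\to0$. Since
$D(\delta)\leq K'\sqrt s$, Lemma~\ref{Transport} applies to $g_s(t)$, with $A=K'$. By
\eqref{Distance}, the ball $B':=B_{s+\ell}(D(\theta^\gamma\delta))$ lies in $\{r<D(\delta)/4\}$. On
$B'$, the warped product $\bar G':=\theta^{-1}\bar g(1-\theta)$ therefore satisfies
\begin{equation}\label{Outer}
v:=\delta^{-1}\big(\bar G'-G(s+\ell)\big)=(\theta\delta)^{-1}w(1-\theta)+O(\delta),\qquad
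|v|_{C^{N+5}}\leq C(K')\,e^{r'/5}.
\end{equation}
Here we have used parabolic smoothing to gain derivatives of $w$.

The flows $g_s(t)$ converge at $p$ to the shrinking cylinder. Along a subsequence, $w/\delta$
converges to a solution $w_\infty$ of the linearized equation. It grows at most exponentially, and
$|w_\infty(0)|\leq C_0e^{|y|}$. Hence $v$ converges locally to $\mc Pw_\infty(0)$. By
Lemma~\ref{Spectrum},
\[
\mc Pw_\infty(0)=I+\mc L_X\gc+e,\qquad\|e\|\leq C_0\theta^{\gamma_m}\leq\tfrac14\theta^\gamma.
\]
The last inequality is a condition on $\theta$ that does not involve $K'$. Because $I$ and $X$ are
polynomial in $y$, we can choose a compactly supported cutoff $\chi(y)$ such that
\[
\big\|(1-\chi)I+\mc L_{(1-\chi)X}\gc\big\|\leq\tfrac14\theta^\gamma.
\]

Transplant $\chi I$ and $\chi X$ to $\mc M$, and let $I'$ be the average of $\chi I$ under the
$\mathrm O(m+1)$-action that preserves $\bar G'$. By admissibility, any limit of elements of these
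actions is an isometry of $\mc C$ that preserves each sphere. Such an isometry fixes $\chi I$. Hence
$I'\to\chi I$ in $C^{N+1}$. Let $\bar G''$ be the pull-back of $\bar G'-\delta I'$ by the time-one flow
of $-\delta\chi X$. It is an admissible warped product, and on compact sets,
\[
\delta^{-1}\big(\bar G''-G(s+\ell)\big)\longrightarrow e+(1-\chi)I+\mc L_{(1-\chi)X}\gc.
\]
The limit has norm at most $\frac12\theta^\gamma$. Outside a large compact set, $\bar G''=\bar G'$, and
the bound in \eqref{Outer} is less than $\theta^\gamma e^{r'}$. So $G(s+\ell)$ is
$\theta^\gamma\delta$-symmetric far along the sequence, a contradiction.
\end{proof}

\begin{corollary}
The estimates in Parts~\textsc{(ii)} and~\textsc{(iv)(b)} of the Main Theorem hold.
\end{corollary}

\begin{proof}
By the Assumption, $G(s)$ is $\delta_*$-symmetric for all large $s$. Since $\gamma<1$, we can iterate
Lemma~\ref{Improve} indefinitely. So $G(s)$ is $\delta$-symmetric with $\delta$ comparable to
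$e^{-\gamma s}$. If $K'\sqrt\gamma>A$, the error on $B_s(A\sqrt s)$ is at most $Ce^{-\gamma s+A\sqrt s}$.
Because $\gamma<\gamma_m$ was arbitrary, this proves the estimate in \textsc{(ii)}.

Now let $j=k$, and fix a large constant $A'$. By \eqref{Size}, $R(x,t)^{-1}$ is comparable to
$T-t+\sigma(x)$. If $4\sigma(x)\leq A'^2(T-t)$, then $x\in B_s(2A'\sqrt s)$ by \eqref{Radial}, and
\textsc{(iv)(b)} follows from \textsc{(ii)}.

Otherwise, let $s$ be the earlier rescaled time with $e^{-s}=4\sigma(x)/A'^2$. By \eqref{Radial}, $x$
lies at $G(s)$-distance $(A'+o(1))\sqrt s$ from $p$. On the $G(s)$-ball of radius
$D=\frac12A'\sqrt s$ about $x$, we then have $\sigma\geq e^{-s}$. So by \eqref{Size}, the flow $g_s$
satisfies the hypotheses of Lemma~\ref{Transport} there for every $t_1<1$, with constants $\Lambda_a$
independent of $A'$. By \textsc{(ii)}, we may take $\delta=e^{-\gamma s}$. If $cA'^2\geq4$, the lemma
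shows that $g_s$ stays $O(e^{-\gamma s})$-close to a warped product on bounded neighborhoods of $x$.
Since $R(x,t)$ is comparable to $e^s$ and $\gamma$ was arbitrary, this proves \textsc{(iv)(b)}.
\end{proof}

\section{Estimates in the degenerate directions}\label{Degenerate}

If $z$ solves the heat equation along a Ricci flow, then $\sup|\nabla z|$ does not increase, and
$h=\nabla^2z$ solves $\partial_th=\Delta_Lh$. We prove Part~\textsc{(iii)} by counting the solutions
whose Hessians decay slowly.

We use the charts $\Phi_i$ of Lemma~\ref{Shape}, whose radii are $D_i=D(\ve_i)\leq C\sqrt{s_i}$. We take
$A$ large. Let $\mc H$ be the space of first spherical harmonics if $m\geq3$, and let $\mc H=0$ if
$m=2$. Fix a large index $i_0$. Let $\mc Z$ be the space of solutions of the heat equation on
$\mc M$ whose values at rescaled time $s_{i_0}$ are
\[
e^{-s_{i_0}/2}\,\chi(|y|/D_{i_0})\,(b\cdot y+\vp),\qquad b\in\mb R^k,\quad\vp\in\mc H.
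\]
Here $\chi=1$ on $[0,\frac12]$ and $\chi=0$ near $[1,\infty)$. Then $\dim\mc Z=k+\dim\mc H$. We write
$[z]:=|b|+\sup|\vp|$, so that $|\nabla z|\leq C[z]$.

Let $h_i:=e^{s_i/2}\nabla^2z$ at time $s_i$, measured in $G(s_i)$, and let
$\hat h_i:=\chi(|y|/D_i)\Phi_i^*h_i$. In this section, weighted norms use $C^{2,1/2}$ in place of
$C^{N,1/2}$. By Lemma~\ref{Spectrum}, the part of $\hat h_i$ of negative rate is
\[
\Pi_0\hat h_i=(a_i+q_i\cdot y+\vp_i)\,g_S,\qquad a_i\in\mb R,\quad q_i\in\mb R^k,\quad\vp_i\in\mc H.
\]
Let $V_i:=|a_i|+|q_i|+\sup|\vp_i|$. Let $W_i$ be the sum of $\|(1-\Pi_0)\hat h_i\|$, of
$e^{-s_i}[z]$, and of the norm of $h_i$ with weight $e^{-r}$ on
$B_{s_i}(A\sqrt{s_i})\setminus\Phi_i(\mc C_{D_i/2})$. Set $\eta_i:=V_i+W_i$. All error terms in the next
lemma are uniform in $z$ and $i_0$.

\begin{lemma}\label{Hessian}
One has
\begin{align*}
a_{i+1}&=\theta^{-1/2}a_i+o(\eta_i),&q_{i+1}&=q_i+o(\eta_i),\\
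\vp_{i+1}&=\theta^{\mu_0}\vp_i+o(\eta_i),&W_{i+1}&\leq\tfrac14\theta^\alpha W_i+o(\eta_i),
\end{align*}
and $|a_i|+|q_i|\leq C[z]/s_i$. More precisely,
\begin{equation}\label{qlaw}
q_{i+1}=q_i-4\ell Q_iq_i+O\Big(\frac{\eta_i-|q_i|}{s_i}\Big)+o\Big(\frac{\eta_i}{s_i}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We work in the flow $g_{s_i}(t)$ on the ball of radius $\rho=A\sqrt{s_i}$. By \eqref{Bounded} and the
gradient bound, $|h|\leq C[z]$ there, and $(\partial_t-\Delta)|h|\leq C|h|$. We compare $|h|$ with
\[
C\eta_ie^{\tilde r+Ct}+C[z]\,e^{\lambda(\tilde r-\rho+2)+C\lambda^2t},
\]
where $\lambda$ is a small multiple of $\rho$. On $\{r\leq\rho/2\}$, the second term is at most
$e^{-cA^2s_i}[z]$, which is $o(\eta_i)$ for $A$ large. So $|h|\leq C\eta_ie^r$ there, with derivatives.
By \eqref{Distance}, it follows that $|h_{i+1}|\leq C(A)\eta_ie^{r'/5}$. Thus the outer part of
$h_{i+1}$ has norm $o(\eta_i)$. Passing to limits as in Lemma~\ref{Improve} gives
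$\|\hat h_{i+1}-\sqrt\theta\,\mc P\hat h_i\|=o(\eta_i)$. The four recursions now follow from
Lemma~\ref{Spectrum}, provided that $C_0\sqrt\theta\leq\frac14\theta^\alpha$.

The tensor $\Phi_i^*h_i$ differs from a $\gc$-Hessian by $O(|\nabla u_i|\,[z])$. The $g_S$-trace of a
$\gc$-Hessian integrates to zero over each sphere. This bounds $|a_i|+|q_i|$.

To prove \eqref{qlaw}, write the equation for $h$ in the Ricci--DeTurck coordinates of
Lemma~\ref{Step}. Its coefficients differ from those on the cylinder by terms linear in $w_1$, up to
$O(\ve_i^2e^{2|y|})$. Pair it with the Gaussian solution of the adjoint equation on the cylinder that
computes $q$, cut off in $\mc C_{D_i/2}$. This gives
\[
q_{i+1}=q_i+\mathfrak b(u_i,\hat h_i)+O\big(\ve_i(\eta_i-|q_i|)\big)+o(\eta_i/s_i),
\]
where $\mathfrak b$ is a fixed bounded bilinear map. The two error terms account for the translation
and for the flow of $X$ at the end of the step. By \eqref{Qlaw}, we need only compute
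$\mathfrak b\big(H_Q,(q\cdot y)g_S\big)$.

As in Lemma~\ref{Step}, this is a computation on a warped product. The mixed sectional
curvatures, the gradient of $\phi$, and the base components of $h$ all vanish to first order in $Q$,
so their products are negligible. The eigenvalue $\zeta$ of $h$ on the fiber therefore satisfies
$\partial_t\zeta=\Delta_y\zeta+e^{-\phi}\zeta/(1-t)$, up to $O(|Q|^2)$. After rescaling, this is
\[
\partial_s\zeta=\Delta_y\zeta-\tfrac12y\cdot\nabla\zeta+\tfrac12\zeta-h_Q\zeta.
\]
The component of $h_Q\,(q\cdot y)$ in Hermite degree one is $4(Qq)\cdot y$. The factor $e^\phi$ that
converts $\zeta$ to the coefficient of $g_S$ has the same first-order effect at both ends. Hence
$\mathfrak b\big(H_Q,(q\cdot y)g_S\big)=-4\ell Qq$.
\end{proof}

\begin{lemma}\label{Count}
The space $\mc Z_0:=\{z\in\mc Z:\eta_i=O(e^{-\alpha s_i})\}$ has dimension at least $k-j$. Each
$z\in\mc Z_0$ satisfies $V_i\leq W_i\leq\theta^{\alpha(i-i_0)}W_{i_0}$ for all $i\geq i_0$.
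\end{lemma}

\begin{proof}
We draw three conclusions from Lemma~\ref{Hessian}.

First, $\eta_{i+1}\leq\frac12\eta_i+C[z]/s_i$, so that $\eta_i=O(1/s_i)$.

Second, given $\beta>0$, one has $|a_i|\leq\beta\eta_i$ for all $z$ and all $i\geq i(\beta)$. Otherwise
$a_i$ would grow exponentially, as $U_i^+$ did in Lemma~\ref{Shape}.

Third, $V_{i+1}\geq\theta^{1/4}V_i-o(\eta_i)$, because $\mu_0\leq\frac14$ when $\mc H\neq0$. So if
$V_i>W_i$ at one index, then this persists, $W_i/V_i\to0$, and $z\notin\mc Z_0$. If it never happens,
then $W_{i+1}\leq\theta^\alpha W_i$ for all $i$, and $z\in\mc Z_0$. This proves the last claim of the lemma.

Let $\mc Z_1$ be a complement of $\mc Z_0$, and fix a small $\beta$. The condition $W_i<\beta V_i$ is
open in $z$, and it persists once $i$ is large. By compactness of the unit sphere, it holds for all
nonzero $z\in\mc Z_1$ at every sufficiently large index.

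Let $P_i$ be the projection onto the top $j$ eigenvectors of $Q_i$. By \eqref{Qlaw} and the
spectral gap of $Q_i$, one has $|P_{i+1}-P_i|=o(1/s_i)$. Suppose that $\dim\mc Z_1>j+\dim\mc H$. Then
at a large index, some nonzero $z\in\mc Z_1$ has $\vp_i=0$ and $P_iq_i=0$. From that index on,
Lemma~\ref{Hessian} gives $\eta_i-|q_i|\leq4\beta|q_i|$. For $\beta$ small, \eqref{qlaw} becomes
\[
\Big|q_{i+1}-q_i+\frac\ell{s_i}P_iq_i\Big|\leq\frac\ell{10s_i}|q_i|.
\]
It follows that the inequality $|P_iq_i|\leq|(1-P_i)q_i|$ persists, and that each step multiplies
$|(1-P_i)q_i|$ by at least $1-\ell/(5s_i)$. Hence $|q_i|\geq cs_i^{-1/5}$, which contradicts
$\eta_i=O(1/s_i)$. So $\dim\mc Z_1\leq j+\dim\mc H$.
\end{proof}

\begin{corollary}
Part~\textsc{(iii)} of the Main Theorem holds.
\end{corollary}

\begin{proof}
On $\mc C$, the Hessian of $b\cdot y+\vp$ is $-\mu_0\vp g_S$. So as $i_0\to\infty$, one has
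$W_{i_0}=o([z])$ and $\vp_{i_0}=-\mu_0\vp+o([z])$. For $z\in\mc Z_0$, Lemma~\ref{Count} then gives
$\vp=o([z])$ and $\sum\eta_i=o([z])$. In particular, $|\nabla z|(p)=(1+o(1))[z]$ initially.

Since $\partial_t|\nabla z|^2=2\langle\nabla z,\operatorname{div}\nabla^2z\rangle$, the value
$|\nabla z|(p)$ changes by at most $C\eta_i$ during the $i$-th step. So the quadratic forms
$|\nabla z|^2(p,t)$ on $\mc Z_0$ converge to a positive definite limit, at the rate $e^{-\alpha s}$.
Choose $z_1,\dots,z_{k-j}$ orthonormal for the limit. By the proof of Lemma~\ref{Hessian}, their
rescaled Hessians are at most $Ce^{-\alpha s+A\sqrt s}$ on $B_s(\frac15A\sqrt s)$. We integrate this
bound from $p$. Since $A$ and $\alpha<\frac12$ were arbitrary, the result follows.
\end{proof}

\appendix

\section{Solutions that agree on a large ball}\label{Local}

We prove Lemma~\ref{Gaussian} by adding a weight to the energy method of Kotschwar \cite{Kot14}.
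Let $h=g-\tilde g$, $Y=\Gamma-\tilde\Gamma$, and $S=\Rm-\widetilde{\Rm}$, with curvatures regarded as
$(3,1)$-tensors. Under our curvature bounds, the computations of \cite{Kot14} give
\begin{gather*}
|\partial_th|\leq C|S|,\qquad|\partial_tY|\leq C\big(|h|+|Y|+|\nabla S|\big),\\
|\partial_tS-\Delta S-\operatorname{div}Z|\leq C\big(|h|+|Y|+|S|\big),\qquad|Z|\leq C\big(|h|+|Y|\big).
\end{gather*}
Let $r$ be the initial distance from $x$, and let $\chi$ cut off between $r=D-1$ and $r=D$. For
$\lambda\geq1$, set
\[
\mc E(t):=\int\big(|h|^2+|Y|^2+|S|^2\big)\chi^2e^{-2\lambda r}\,d\mu_{g(t)}.
\]
The ball has volume at most $e^{CD}$. Integrating by parts and absorbing the terms in $\nabla S$,
we get
\[
\mc E'\leq C\lambda^2\mc E+e^{CD-2\lambda(D-1)},\qquad\mc E(0)=0.
\]
Given $t$, we choose $\lambda=D/(Ct)$. Then the $L^2$ norms of $h,Y,S$ on $\{r<1\}$ are at most
$e^{-cD^2/t}$.

Call a tensor \emph{negligible} if it satisfies a pointwise bound of this form near $x$, for some
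$c>0$. By interpolation, a tensor with such an $L^2$ bound is negligible if its first derivative is
bounded by a power of $1/t$. Likewise, the derivative of a negligible tensor is negligible if its
second derivative is bounded by a power of $1/t$. The tensors $Y$ and $\tilde\nabla Y$ are bounded, by
integration in time. Hence $h,Y,S$ are negligible.

Let $S_a:=\nabla^a\Rm-\tilde\nabla^a\widetilde{\Rm}$. Shi's estimates bound $\tilde\nabla^2S_a$ by a
power of $1/t$, and $S_{a+1}=\tilde\nabla S_a+Y*\nabla^a\Rm$. By induction, every $S_a$ is
negligible. Finally, we differentiate $\partial_th=-2(\Rc-\widetilde{\Rc})$. This shows that
$\partial_t\tilde\nabla^ah$ is the sum of a trace of $S_a$, a term bounded by $C|\tilde\nabla^ah|$, and
terms that contain a factor $\tilde\nabla^bh$ with $b<a$, whose coefficients are bounded by powers of
$1/t$. By induction and Gronwall's inequality, every $\tilde\nabla^ah$ is negligible.\qed

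\section{The linearization at the cylinder}\label{Linear}

Here we prove Lemma~\ref{Spectrum}. The operator $L$ preserves the splitting of a tensor into its
axial, mixed, and spherical parts. Its eigentensors are products of Hermite polynomials in $y$
with eigentensors on the sphere. A Hermite polynomial of degree $d$ adds $d/2$ to the rate.

On the unit sphere, the Lichnerowicz eigenvalues are as follows \cite{Bou99}. They are $l(l+m-1)$
on functions, $(l+1)(l+m-2)$ with $l\geq1$ on coclosed one-forms, and $l(l+m-1)+2(m-1)$ with
$l\geq2$ on transverse traceless tensors. All other eigentensors are obtained from these by
differentiation or by multiplication by the metric. To pass to rates, we divide by $2(m-1)$, and
subtract $\frac12$ for each spherical index.

Let $\mu_1:=m/(2m-2)=\mu_0+\frac12$ and $\mu_2:=2/(m-1)$. Then $\gamma_m=\min\{\mu_1,\mu_2\}\leq1$.
The $y$-independent eigentensors of rate less than $\gamma_m$ are listed below. Here $J$ is a Killing
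field of the sphere, and $\odot$ is the symmetrized product.
\[
\begin{array}{c|ccccc}
\text{tensor}&g_S&dy_a\odot dy_b&\vp g_S&d\vp\odot dy_a&J^\flat\odot dy_a\\ \hline
\text{rate}&-1&0&\mu_1-1&\mu_1-\frac12&\frac12
\end{array}
\]
(The last entry has rate less than $\gamma_m$ only if $m\leq4$.) Indeed, the remaining axial and
mixed eigentensors have rate at least $\mu_1$, with equality for $\vp\,dy_a\odot dy_b$. The remaining
spherical ones have rate at least $\mu_2$, with equality for $\psi g_S$ when $\psi$ is a second
spherical harmonic.

The first two columns generate invariant tensors. Below the rate $\gamma_m$, the third column allows
only Hermite degrees $d\leq1$, and the last two allow only $d=0$. These tensors are spanned by the Lie
derivatives of $\gc$ along
\[
\nabla\vp,\qquad y_a\nabla\vp,\qquad\vp\,\partial_{y_a},\qquad y_aJ.
\]
This proves \textsc{(a)} and \textsc{(b)}.

For \textsc{(c)}, let $v=(1-\Pi_\mu)u$, where $|u|\leq e^{|y|}$. Then $|v|\leq C_0e^{|y|}$ and
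$\|e^{\lambda L}v\|_{\mc G}\leq C_0e^{-\mu\lambda}$. Since $2\Rm\leq1$ on symmetric tensors, $e^{\lambda L}$
is dominated by $e^\lambda$ times the scalar drift heat semigroup. For $\lambda\geq1$, Mehler's formula
thus gives
\[
|e^{\lambda L}f|\leq C_0e^\lambda\exp\big(e^{-\lambda}|y|^2\big)\|f\|_{\mc G}\qquad\text{and}\qquad
|e^{\lambda L}v|\leq C_0e^\lambda\exp\big(e^{-1/2}|y|\big).
\]
Set $\lambda_y:=1+2\log(1+|y|)$. If $\lambda\geq\lambda_y$, we apply the first bound for the time
$\lambda_y$ to $f=e^{(\lambda-\lambda_y)L}v$. If $\lambda<\lambda_y$, we apply the second. In both cases,
\[
|e^{\lambda L}v|\leq C_0e^{-\mu\lambda}(1+|y|)^{4}\exp\big(e^{-1/2}|y|\big)\leq C_0e^{-\mu\lambda}e^{|y|}.
\]
We take $\lambda=\ell-1$, and use parabolic smoothing during the last unit of time.\qed

\section{Solutions that attain the optimal rate}\label{Optimal}

Let $E=\vp\,dy_1^2$ if $m\leq4$, and let $E=\psi g_S$ if $m\geq5$. By Appendix~\ref{Linear}, $E$ has rate
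$\gamma_m$. For $y$-independent tensors, the rescaled form of \eqref{DeTurck} is an autonomous
parabolic system $\partial_su=Lu+\mc N(u)$ on the compact manifold $\mc S^m$, in which $\mc N$ vanishes to
second order.

Choose $\mu\in(\gamma_m,2\gamma_m)$ that is not a rate. On parabolic H\"older spaces over $s\geq0$ with
weight $e^{\mu s}$, the operator $\partial_s-L$ has a bounded right inverse. One obtains it by
integrating the modes of rate less than $\mu$ from $s=\infty$, and the others from $s=0$. For small
$\lambda>0$, the contraction mapping principle then gives a solution
\[
u=\lambda e^{-\gamma_ms}E+O(e^{-\mu s}).
\]
Undoing the rescaling and the gauge yields a translation-invariant Ricci flow on $\mc C$. It descends
to $\mc T^k\times\mc S^m$, where it satisfies the Assumption at every point.

The linearized scalar curvature of $E$ is $\mu_1\vp$ in the first case, and $(\frac m2+1)\psi$ in the
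second. So the scalar curvature of $G(s)$ is a function on $\mc S^m$ whose oscillation is at least
$ce^{-\gamma_ms}$. On the other hand, the warped products in Part~\textsc{(ii)} have constant scalar
curvature along each fiber, and their fibers are graphs over $\mc S^m$. Hence
\[
\sup_{B_s(A\sqrt s)}|G(s)-\bar G(s)|_{C^2}\geq c\,(T-t)^{\gamma_m}.
\]
Here, as throughout Section~\ref{Sharper}, the warped products are admissible, meaning that their
fibers are the collapsing spheres. This completes the proof of the Main Theorem.

\end{document}
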